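\documentclass[a4paper,11pt]{article}

\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\title{Bounded degeneracies in the spectrum of the Lieb--Liniger gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The energy levels of $N \geq 2$ free bosons on a circle have unbounded multiplicities. We prove that the multiplicities become bounded in the presence of a repulsive point interaction, for every $N$ and every value of the coupling constant. We deduce that the $L^2$-normalized eigenfunctions of the Lieb--Liniger Hamiltonian are uniformly bounded.
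\end{abstract}

\section{Introduction}
Fix an integer $N \geq 2$ and a real number $c > 0$. The Lieb--Liniger Hamiltonian \cite{LL} is the operator
$$
\mathcal{H} = -\sum_{j = 1}^N \frac{\partial^2}{\partial x_j^2} + 2c \sum_{j > l} \delta(x_j - x_l)
$$
on symmetric functions on $(\R/2\pi\Z)^N$. A circle of any other length reduces to this one by rescaling $c$. We write $\mult(E)$ for the multiplicity of $E$ as an eigenvalue of $\mathcal{H}$. Without the interaction, $\mult(E)$ would count unordered representations of $E$ as a sum of $N$ squares. This count is unbounded, and its average order is $E^{N/2 - 1}$. The interaction moves each level by a bounded amount, so that
\begin{equation}
\label{eTrivial}
\mult(E) \ll_{N, c, \epsilon} E^{N/2 - 1 + \epsilon} \qquad (E \geq 1).
\end{equation}
We regard \eqref{eTrivial} as the trivial bound, since it ignores any splitting caused by the interaction. The absence of large degeneracies is a standard hypothesis in quantum statistical mechanics (see for instance \cite{Tasaki}), but it is hard to verify for a given interacting system. The levels of $\mathcal{H}$ do cross as $c$ varies, and we know of no improvement of \eqref{eTrivial} in the literature that applies to all $N$ and $c$.

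The closest results concern two degrees of freedom. Rudnick--Wigman showed that a sufficiently small Robin parameter removes all multiplicities not caused by symmetry on the square \cite{RW1} and on the equilateral triangle \cite{RW2}; the latter problem is closely related to our case $N = 3$. For small parameters they also bounded the multiplicities on rectangles whose squared aspect ratio is badly approximable \cite[Theorem 1.3]{RW1}. Wang \cite{Wang} treated Schr\"odinger operators on the square $2$-torus whose potential is a generic trigonometric polynomial. Our result needs no smallness, genericity or Diophantine assumption.

\begin{theorem}
\label{tMain}
For every $N \geq 2$ and $c > 0$ there is a constant $C$ such that every eigenvalue $E$ of $\mathcal{H}$ satisfies
$$
\mult(E) \leq C.
$$
\end{theorem}

The proof also limits near-degeneracies. Given $N$ and a compact set $J \subset (0, \infty)$, we obtain constants $A$ and $C$ with
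\begin{equation}
\label{eStrong}
\sum_{E \leq E' \leq E + E^{-A}} \mult(E') \leq C \qquad \text{for all } c \in J \text{ and } E \geq 2.
\end{equation}
We argue by compactness, and we do not obtain explicit values for $A$ or $C$.

The argument combines the Bethe ansatz, as made rigorous by Yang--Yang \cite{YY} and Dorlas \cite{Dorlas}, with the determinant method of Bombieri--Pila \cite{BP} and a theorem of Ax \cite{Ax}. The Bethe ansatz writes each level as an integer plus an interaction energy $\Phi$, which is a bounded function of the $N - 1$ gaps between the quantum numbers. Degeneracies are therefore governed by the integer points on the level sets of $\Phi$.

Pairing a point count with functional transcendence is the strategy of Pila--Zannier \cite{PZ}. The usual counting theorem, due to Pila--Wilkie \cite{PW}, loses a factor $E^\epsilon$ because it covers the level set by small boxes. We avoid this loss by passing to the reciprocals of the gaps, in which $\Phi$ is analytic and all the points lie in one small box. For this to work, the points of a level set must have a common scale. We derive this from a monotonicity estimate for $\Phi$ in Section \ref{sEnergy}.

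In Section \ref{sPoints} we run the determinant method in a single box, over a non-archimedean field that records orders of magnitude. The use of Weierstrass division in place of a parametrization follows Binyamini--Novikov \cite{BN} and Binyamini--Kato \cite{BK}. The outcome is that unbounded degeneracies would make $\Phi$ constant on an algebraic variety of positive dimension. We rule this out in Section \ref{sMain}, which proves Theorem \ref{tMain}.

Large multiplicities are also the reason why eigenfunctions of the free gas can have large sup norms. Integrable systems with uniformly bounded eigenfunctions were studied in the Riemannian setting by Toth--Zelditch \cite{TZ}, and the interacting gas turns out to have this property.

\begin{theorem}
\label{tSup}
For every $N \geq 2$ and $c > 0$ there is a constant $C$ such that every eigenfunction $\psi$ of $\mathcal{H}$ satisfies
$$
\|\psi\|_\infty \leq C \|\psi\|_2.
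$$
\end{theorem}

We deduce this in Section \ref{sSup} from Theorem \ref{tMain} and the Gaudin--Korepin norm formula.

\section{The interaction energy}
\label{sEnergy}
From now on $c$ lies in a fixed compact set $J \subset (0, \infty)$, and implied constants may depend on $N$ and $J$. An \emph{edge} is a pair $e = (j, l)$ with $N \geq j > l \geq 1$. For a vector $x$ with $N$ coordinates we put $x_e := x_j - x_l$ and $|x|^2 := \sum_j x_j^2$. Let $B$ be the incidence matrix, so that $(B^T x)_e = x_e$. Define
$$
\vartheta(x) := \frac{1}{2} - \frac{1}{\pi} \arctan \frac{x}{c}, \qquad a(x) := -\vartheta'(x) = \frac{c}{\pi(x^2 + c^2)}.
$$
For $x > 0$ we have $\vartheta(x) = \pi^{-1} \arctan(c/x)$. The Bethe equations with quantum numbers $n \in \R^N$ are
\begin{equation}
\label{eBethe}
k = n + B\theta, \qquad \theta_e = \vartheta(k_e).
\end{equation}
The map $k \mapsto n$ has Jacobian $I + \Lambda$, where $\Lambda := B \diag(a(k_e)) B^T$ is positive semidefinite. This map is thus the gradient of a strongly convex function, and \eqref{eBethe} has a unique real solution $k$, which depends smoothly on $n$ (see \cite{YY}). In coordinates, \eqref{eBethe} takes the familiar form
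$$
k_j + \frac{1}{\pi} \sum_{l = 1}^N \arctan \frac{k_j - k_l}{c} = n_j + j - \frac{N + 1}{2}.
$$
In particular, $n_1 \leq \dots \leq n_N$ implies $k_1 < \dots < k_N$.

\begin{theorem}[{\cite{Dorlas}}]
\label{tDorlas}
The Bethe wave functions $\psi_n$, for $n \in \Z^N$ with $n_1 \leq \dots \leq n_N$, form an orthogonal basis of the space of symmetric $L^2$-functions, and $\mathcal{H} \psi_n = |k|^2 \psi_n$.
\end{theorem}

For real $n_1 \leq \dots \leq n_N$ we define the gaps $g_r := n_{r + 1} - n_r$ and the interaction energy
\begin{equation}
\label{ePhi}
\Phi(g) := |k|^2 - |n|^2 = 2 \sum_e n_e \theta_e + |B\theta|^2.
\end{equation}
This depends only on $g = (g_1, \dots, g_{N - 1})$, because \eqref{eBethe} is invariant under translating $k$ and $n$ by a multiple of $(1, \dots, 1)$. We have $k = n + O(1)$ and $0 < k_e \theta_e \leq c/\pi$, so $\Phi$ is bounded.

\begin{prop}
\label{pMono}
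There is a constant $g_0$ such that, whenever $g_r \geq g_0$,
$$
\frac{\partial \Phi}{\partial g_r} \asymp g_r^{-3}
$$
uniformly in the other gaps. In particular this derivative is positive.
\end{prop}

\begin{proof}
Call an edge $(j, l)$ \emph{crossing} if $j > r \geq l$. Crossing edges satisfy $k_e \geq g_r - O(1)$, and $k_e = g_r + O(1)$ for $e = (r + 1, r)$. Let $u \in \R^N$ be the indicator vector of $\{r + 1, \dots, N\}$, and put $v := \Lambda u$ and $z := \Lambda k$. Since $xa(x)$ is bounded, $z = O(1)$.

Increasing $g_r$ moves $n$ in the direction $u$, and hence moves $k$ in the direction
$$
(I + \Lambda)^{-1} u = u - v + \Lambda v - \Lambda (I + \Lambda)^{-1} \Lambda v.
$$
It follows that $\frac{1}{2} \partial \Phi/\partial g_r = T_1 + T_2 + T_3$ with
$$
T_1 = \langle k - n, u \rangle - \langle k, v \rangle, \qquad T_2 = \langle z, v \rangle, \qquad T_3 = -\langle z, (I + \Lambda)^{-1} \Lambda v \rangle.
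$$
We have $\vartheta(x) - xa(x) \sim 2c^3/(3\pi x^3)$ as $x \rightarrow \infty$, and therefore
$$
T_1 = \sum_{e \text{ crossing}} \big(\vartheta(k_e) - k_e a(k_e)\big) \asymp g_r^{-3}.
$$
It now suffices to show that $T_2$ and $T_3$ lie between $-O(g_r^{-4})$ and $O(g_r^{-3})$.

Note that $v_j = \varphi(k_j)$, where
$$
\varphi(x) := \sum_{l \leq r} a(x - k_l) \quad \text{for } x \geq k_{r + 1}, \qquad \varphi(x) := -\sum_{j > r} a(k_j - x) \quad \text{for } x \leq k_r.
$$
We insert this into $T_2 = \sum_e k_e a(k_e) v_e$ and group the terms by the set of indices involved. A crossing edge $e$ contributes $2 k_e a(k_e)^2$. The remaining terms come from triples of indices that contain two crossing edges. If the values of $k_e$ on these two edges are $x > y$, then the triple contributes
$$
(x + y) a(x) a(y) + (x - y) a(x - y) \big(a(x) - a(y)\big) = \frac{c^2 (x + y) a(x) a(y)}{(x - y)^2 + c^2}.
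$$
Hence $0 \leq T_2 \ll g_r^{-3}$.

To treat $T_3$, put $d_j := -\varphi'(k_j)$ and $D := \diag(d_j)$. Then $0 \leq d_j \ll g_r^{-3}$, and $\varphi'' \ll g_r^{-4}$ on both half-lines. Consider
$$
(\Lambda v)_j = \sum_{l \neq j} a(k_j - k_l) (v_j - v_l), \qquad z_j = \sum_{l \neq j} a(k_j - k_l)(k_j - k_l).
$$
The crossing edges contribute $O(g_r^{-4})$ to the first sum and $O(g_r^{-1})$ to the second. On the other edges we use Taylor's theorem and the boundedness of $x^2 a(x)$. This gives $\Lambda v = -Dz + O(g_r^{-4})$. With $w := (I + \Lambda)^{-1} z = O(1)$, we obtain
\begin{align*}
T_3 &= \langle w, D(I + \Lambda) w \rangle + O(g_r^{-4}) \\
&= \sum_j d_j w_j^2 + \sum_{e = (j, l)} a(k_e) d_j w_e^2 + \sum_{e = (j, l)} a(k_e) (d_j - d_l) w_l w_e + O(g_r^{-4}).
\end{align*}
The first two sums are non-negative and $O(g_r^{-3})$. In the third sum, $a(k_e)(d_j - d_l)$ is $O(g_r^{-5})$ for crossing edges, and it is $O(a(k_e) k_e g_r^{-4}) = O(g_r^{-4})$ for the others.
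\end{proof}

Let $S$ be a non-empty set of indices, and suppose that $g_r \geq g_0$ for all $r \in S$. Since $\Phi$ is bounded and increasing in these gaps, it has a limit $\Phi_S(g)$ as they all tend to infinity. This limit depends only on the gaps outside $S$. Integrating Proposition \ref{pMono} in one coordinate at a time yields
\begin{equation}
\label{eScale}
\Phi_S(g) - \Phi(g) \asymp \sum_{r \in S} g_r^{-2}.
\end{equation}

\section{Rational points close to the origin}
\label{sPoints}
Fix a sequence of real numbers $R_i \rightarrow \infty$ and a non-principal ultrafilter on the indices $i$. In this section, limits and the words ``almost all'' refer to this ultrafilter. Take the ring of real sequences $(x_i)$ such that, for some $C$, we have $|x_i| \leq R_i^C$ for almost all $i$. On it define
$$
\|x\| := \exp\left(\lim \frac{\log |x_i|}{\log R_i}\right),
$$
and let $\K$ be the quotient by the ideal of sequences with $\|x\| = 0$. This is Robinson's asymptotic field \cite{LR}. It is an ordered field containing $\R$, and it is complete for the non-archimedean absolute value $\|\cdot\|$. We write $\OO$ for its valuation ring, and we use the maximum norm on $\K^s$.

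We say that $x \in \K$ has \emph{height exponent at most $C$} if it is represented by a sequence of rational numbers whose numerators and denominators are at most $R_i^C$ in absolute value.

\begin{theorem}
\label{tDet}
Let $C > 0$ and $0 < \rho < 1$. Let $\Sigma \subset \K^s$ be an infinite set of points of norm at most $\rho$, all of whose coordinates have height exponent at most $C$. Then there exist an irreducible variety $W \subset \mathbb{A}^s_\K$ of positive dimension, in which $W \cap \Sigma$ is Zariski dense, and a smooth point $p \in W \cap \Sigma$ with the following property. If $f \in \OO[[X_1, \dots, X_s]]$ vanishes on $\Sigma$, then its Taylor expansion at $p$ is zero in the completed local ring $\widehat{\OO}_{W, p}$.
\end{theorem}

\begin{proof}
Choose $\varpi \in \K$ with $\rho < \|\varpi\| < 1$, and let $\mathcal{T}$ be the Tate algebra over $\K$ in the variables $Z_\nu = X_\nu/\varpi$. It contains $\OO[[X]]$. We refer to \cite[Chapter 2]{Bosch} for its basic properties.

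As $\mathcal{T}$ is Noetherian, we may replace $\Sigma$ by an infinite subset whose vanishing ideal $\mathfrak{p} \subset \mathcal{T}$ is maximal among the vanishing ideals of infinite subsets. Every element outside $\mathfrak{p}$ then has finitely many zeros in $\Sigma$, so $\mathfrak{p}$ is prime. Put $m := \dim \mathcal{T}/\mathfrak{p}$. We have $m \geq 1$, because $\Sigma$ is infinite. Let $W$ be the Zariski closure of $\Sigma$. It has positive dimension, and it is irreducible since its ideal is $\mathfrak{p} \cap \K[X]$. We claim that $\dim W \leq m$.

By Noether normalization, $\mathcal{T}/\mathfrak{p}$ is a finite module over a Tate algebra $\K\langle Y_1, \dots, Y_m \rangle$. The standard proof uses only Weierstrass division and substitutions of the form $Z_\nu \mapsto Z_\nu + Z_\mu^b$ with $b \geq 1$. So we may take the $Y_\nu$ in $\Z[Z_1, \dots, Z_s]$ with no constant term. Their values on $\Sigma$ then have norm at most $\rho_1 := \rho/\|\varpi\| < 1$.

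Let $b_1, \dots, b_q \in \mathcal{T}$ have Gauss norm at most $1$ and generate this module. By the open mapping theorem there is an $M$ such that every $f \in \mathcal{T}$ of Gauss norm at most $1$ has a convergent expansion
$$
f \equiv \sum_{\mu = 1}^q \sum_{\alpha \in \Z_{\geq 0}^m} \gamma_{\mu, \alpha} b_\mu Y^\alpha \bmod \mathfrak{p}, \qquad \|\gamma_{\mu, \alpha}\| \leq M.
$$
Take $D$ such functions $f_1, \dots, f_D$ and points $p_1, \dots, p_D \in \Sigma$, and expand $\Delta := \det(f_\lambda(p_\nu))$ multilinearly in the rows. A non-zero term involves $D$ distinct pairs $(\mu, \alpha)$. If $L := \lfloor (D/2q)^{1/m} \rfloor$, then at most $qL^m \leq D/2$ pairs have $\alpha_1 + \dots + \alpha_m < L$. Hence
\begin{equation}
\label{eUpper}
\|\Delta\| \leq M^D \rho_1^{LD/2}.
\end{equation}

Suppose that $\dim W > m$, so that some $m + 1$ of the coordinates $X_\nu$ are algebraically independent on $W$. Let the $f_\lambda$ be the $D = d^{m + 1}$ monomials of degree less than $d$ in each of these coordinates. They are linearly independent on $\Sigma$, so we can choose the $p_\nu$ with $\Delta \neq 0$. Now $\Delta$ is represented by rational numbers with denominators at most $R_i^{C(m + 1)dD}$, almost all of them non-zero. Therefore $\|\Delta\| \geq e^{-C(m + 1)dD}$. Since $L$ grows like $d^{1 + 1/m}$, this contradicts \eqref{eUpper} for large $d$, and the claim follows.

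Finally, choose $p \in \Sigma$ in the smooth locus of $W$. The completion of $\mathcal{T}/\mathfrak{p}$ at $p$ is a quotient of $\widehat{\OO}_{W, p}$, both being quotients of $\K[[X - p]]$. It has dimension $m$, because all maximal ideals of an affinoid domain have the same height. On the other hand, $\widehat{\OO}_{W, p}$ is a domain of dimension at most $m$. The two rings are therefore equal, which means that $\mathfrak{p}$ maps to zero in $\widehat{\OO}_{W, p}$.
\end{proof}

Our power series will come from the following construction.

\begin{lemma}
\label{lSeries}
Let $f_i$ be holomorphic functions on a fixed polydisc about $0 \in \C^s$, real at real points, with $\sup |f_i| \leq R_i^{o(1)}$. Their Taylor coefficients define a series $f \in \OO[[X]]$, compatibly with sums, products and partial derivatives. If $x \in \K^s$ is represented by $(x_i)$ and $\|x\| < 1$, then $f(x)$ is represented by $(f_i(x_i))$.
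\end{lemma}

\begin{proof}
By Cauchy's estimates, each fixed Taylor coefficient of $f_i$ is at most $R_i^{o(1)}$ in absolute value. The compatibilities can be checked coefficient by coefficient. For fixed $L$, the terms of degree at least $L$ contribute at most $R_i^{o(1)} |x_i|^L$ to $f_i(x_i)$. Thus $f(x)$ and the class of $(f_i(x_i))$ differ by an element of norm at most $\|x\|^L$, for every $L$.
\end{proof}

\section{Proof of main theorem}
\label{sMain}
In this section we prove \eqref{eStrong}. This implies Theorem \ref{tMain}, as the spectrum below $2$ is finite. We first show that the interaction energy is not constant in any algebraic family of quantum numbers, for which we need the following result.

\begin{theorem}[{\cite[Theorem 3]{Ax}}]
\label{tAx}
Let $\Omega$ be a field of characteristic zero with derivations $\partial_1, \dots, \partial_m$ and field of constants $\Omega_0$. Let $y_1, \dots, y_h \in \Omega$ be linearly independent over $\Q$ modulo $\Omega_0$, and let $z_1, \dots, z_h \in \Omega^\ast$ satisfy $\partial_\mu z_\nu = z_\nu \partial_\mu y_\nu$ for all $\mu, \nu$. Then the transcendence degree of $\Omega_0(y_1, \dots, y_h, z_1, \dots, z_h)$ over $\Omega_0$ is at least $h + \operatorname{rank}(\partial_\mu y_\nu)$.
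\end{theorem}

In the next lemma, $c$ is a positive element of $\K$ and $\Omega$ is the fraction field of $\K[[t_1, \dots, t_m]]$, with $m \geq 1$. We write $df$ for the vector of partial derivatives of $f \in \Omega$.

\begin{lemma}
\label{lTrans}
Let $\mathcal{E}$ be a set of edges and let $n \in \Omega^N$. Assume that the field $F := \K(n_e : e \in \mathcal{E})$ contains $t_1, \dots, t_m$ and has transcendence degree $m$ over $\K$. Let $\theta_e \in \Omega$ be zero for $e \notin \mathcal{E}$, put $k := n + B\theta$, and assume that
\begin{equation}
\label{eODE}
d\theta_e = -a(k_e) \, dk_e \qquad (e \in \mathcal{E}).
\end{equation}
Then $2 \sum_{e \in \mathcal{E}} n_e \theta_e + |B\theta|^2$ does not lie in $\K$.
\end{lemma}

\begin{proof}
By \eqref{eODE}, the $\Omega$-span of the $d\theta_e$ contains $dk_e$, and hence $dn_e$, for every $e \in \mathcal{E}$. So it contains $dt_1, \dots, dt_m$ and has dimension $m$. Among the $\theta_e$, choose a basis $\tau_1, \dots, \tau_h$ of their $\Q$-span modulo $\K$. Then
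$$
\theta = \theta^0 + \sum_{\nu = 1}^h \tau_\nu w_\nu,
$$
where $\theta^0$ has entries in $\K$ and the $w_\nu$ have rational entries. The $d\tau_\nu$ have rank $m$.

For $e \in \mathcal{E}$, the element $z_e := (k_e + c\sqrt{-1})/(k_e - c\sqrt{-1})$ lies in $F(\tau_1, \dots, \tau_h, \sqrt{-1})$. By \eqref{eODE} it satisfies $dz_e/z_e = 2\pi\sqrt{-1} \, d\theta_e$. Applying Theorem \ref{tAx} in $\Omega(\sqrt{-1})$, we find that $F(\tau_1, \dots, \tau_h)$ has transcendence degree at least $h + m$ over $\K$. Hence the $\tau_\nu$ are algebraically independent over $F$.

Suppose that $2 \sum_e n_e \theta_e + |B\theta|^2 \in \K$. This expression is a polynomial in the $\tau_\nu$ over $F$, in which $\tau_\nu^2$ has coefficient $|Bw_\nu|^2$. So $Bw_\nu = 0$ for all $\nu$, and $B\theta$ is constant. For each partial derivative $\partial$ we then have $\partial k = \partial n$ and
$$
0 = -\langle \partial n, B \partial\theta \rangle = \sum_{e \in \mathcal{E}} a(k_e) (\partial n_e)^2.
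$$
The order on $\K$ extends to $\Omega$, and every $a(k_e)$ is positive. Thus $\partial n_e = 0$ for all $\partial$ and all $e \in \mathcal{E}$. This gives $F = \K$, contrary to $m \geq 1$.
\end{proof}

Assume now that \eqref{eStrong} fails. For every $i$ there are then $c_i \in J$ and $E_i \geq 2$ such that, at coupling $c_i$, more than $i$ of the levels in Theorem \ref{tDorlas} lie in $[E_i, E_i + E_i^{-i}]$. Since $\Phi$ is bounded, the integer $|n|^2$ takes only $O(1)$ values on these levels. At most two vectors $n$ have the same norm and the same gaps. We obtain finite sets $G_i \subset \Z_{\geq 0}^{N - 1}$ with $|G_i| \rightarrow \infty$ such that
\begin{equation}
\label{eClose}
|g| \ll E_i^{1/2} \quad \text{and} \quad |\Phi(g) - \Phi(g')| \leq E_i^{-i} \qquad (g, g' \in G_i),
\end{equation}
where $\Phi$ is formed with $c = c_i$. By \emph{refining} we mean passing to a subsequence of the indices $i$ and to subsets of the $G_i$ whose sizes still tend to infinity.

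\begin{lemma}
\label{lTypes}
After refining, there are $R_i \rightarrow \infty$ with $R_i \ll E_i^{1/2}$, and constants $\eta, C > 0$, such that each index $r$ has one of the following types:
\begin{itemize}
\item \emph{short:} $g_r$ is constant on each $G_i$, and $g_r \leq R_i^{o(1)}$;
\item \emph{long:} $R_i^\eta \leq g_r \leq R_i^C$ on $G_i$;
\item \emph{huge:} $\min_{g \in G_i} \log g_r/\log R_i \rightarrow \infty$.
\end{itemize}
Moreover, for some long index $r$ the coordinate $g_r$ is injective on every $G_i$.
\end{lemma}

\begin{proof}
Any function on $G_i$ is constant or injective on a subset of size at least $|G_i|^{1/2}$. After refining, there is therefore a non-empty set $S$ such that $g_r$ is injective on every $G_i$ for $r \in S$, and constant on every $G_i$ for $r \notin S$. Discard the points with $g_r < |G_i|/2N$ for some $r \in S$. By injectivity this removes at most $|G_i|/2 + N$ points. Then
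$$
R_i := \min \{g_r : g \in G_i, \ r \in S\}
$$
tends to infinity, and we keep it fixed in later refinements. The function $\Phi_S$ is constant on $G_i$, and $E_i^{-i} = o(R_i^{-2})$. Hence \eqref{eScale} and \eqref{eClose} show that
\begin{equation}
\label{eMin}
\min_{r \in S} g_r \ll R_i \qquad \text{for every } g \in G_i.
\end{equation}

We now treat the indices $r$ in turn. Let $\mu_i$ be a median of $\log(2 + g_r)/\log R_i$ on $G_i$, and pass to a subsequence on which $\mu_i$ has a limit in $[0, \infty]$. If the limit is infinite, we keep the upper half of $G_i$, and $r$ is huge. Otherwise we keep the lower half. In this case an index $r \in S$ is long, because $g_r \geq R_i$, and an index $r \notin S$ is short or long according as the limit is zero or positive. By \eqref{eMin}, the indices in $S$ are not all huge.
\end{proof}

For an edge $e = (j, l)$ we have $n_e = g_l + \dots + g_{j - 1}$. We call $e$ short if all these gaps are short, huge if one of them is huge, and long otherwise. If $e$ is short, then $n_e$ depends only on $i$.

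Introduce a complex variable $X_e$ for each edge that is not short. For each $i$, consider the following system, with $c = c_i$ and unknown $\xi \in \C^N$:
\begin{equation}
\label{eSystem}
\xi = B\theta, \qquad \theta_e =
\begin{cases}
\vartheta(n_e + \xi_e) & \text{if $e$ is short,} \\[2pt]
\dfrac{1}{\pi} \arctan \dfrac{c X_e}{1 + \xi_e X_e} & \text{otherwise.}
\end{cases}
\end{equation}
At $X = 0$ it has a real solution $\xi = O(1)$, by the convexity argument used for \eqref{eBethe}. There the Jacobian of $\xi - B\theta$ with respect to $\xi$ is the identity plus a positive semidefinite matrix. Moreover $\vartheta$ is holomorphic and bounded on the strip $|\operatorname{Im} x| < c/2$. The implicit function theorem therefore gives holomorphic solutions $\xi(X)$ and $\theta(X)$ on a polydisc independent of $i$. They are bounded independently of $i$, and real for real $X$.

If $e$ is not short, \eqref{eSystem} shows that
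\begin{equation}
\label{eTheta}
\theta_e = X_e \sigma_e, \qquad \sigma_e = \frac{c}{\pi} + X_e \sigma_e^\ast
\end{equation}
with $\sigma_e$ and $\sigma_e^\ast$ holomorphic and uniformly bounded. Differentiating \eqref{eSystem} gives
\begin{equation}
\label{eCleared}
\begin{aligned}
\big((n_e + \xi_e)^2 + c^2\big) \, d\theta_e &= -\frac{c}{\pi} \, d\xi_e && \text{if $e$ is short,} \\
\big((1 + \xi_e X_e)^2 + c^2 X_e^2\big) \, d\theta_e &= \frac{c}{\pi} \big(dX_e - X_e^2 \, d\xi_e\big) && \text{otherwise.}
\end{aligned}
\end{equation}
Define
$$
\Psi_i(X) := 2 \sum_{e \text{ short}} n_e \theta_e + 2 \sum_{e \text{ not short}} \sigma_e + |B\theta|^2,
$$
so that $\sup |\Psi_i| \leq R_i^{o(1)}$. For $g \in G_i$, let $X(g)$ be the point with coordinates $1/n_e$. When $i$ is large, this point lies in our polydisc and $k = n + \xi(X(g))$ is a real solution of \eqref{eBethe}. By uniqueness and \eqref{ePhi},
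\begin{equation}
\label{eMatch}
\Phi(g) = \Psi_i(X(g)).
\end{equation}

Form the field $\K$ from the sequence $R_i$. The sequences $c_i$ and $n_e$, for $e$ short, define elements of $\OO$, which we denote by $c$ and $n_e$. By Lemma \ref{lSeries}, the functions above define series $\xi, \theta, \sigma, \sigma^\ast, \Psi$ with coefficients in $\OO$. These satisfy $\xi = B\theta$, \eqref{eTheta}, \eqref{eCleared} and the formula defining $\Psi$.

Enumerate each $G_i$. For $\nu \geq 1$, applying $g \mapsto X(g)$ to the $\nu$-th element of $G_i$ gives a sequence defined for all large $i$, and hence a point $p_\nu$ over $\K$ of norm at most $e^{-\eta}$. Its huge coordinates are zero, and its long coordinates have height exponent at most $C + 1$. The points $p_\nu$ are distinct: the injective long gap takes values whose reciprocals differ by at least $R_i^{-2C}$. Furthermore, $(E_i^{-i})$ is zero in $\K$. So \eqref{eClose}, \eqref{eMatch} and Lemma \ref{lSeries} show that $\Psi(p_\nu)$ is an element $\lambda \in \OO$ independent of $\nu$.

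Apply Theorem \ref{tDet} to $\Sigma = \{p_1, p_2, \dots\}$. We obtain a variety $W$ of dimension $m \geq 1$ and a smooth point $p$ such that $\Psi = \lambda$ in $\widehat{\OO}_{W, p}$. Choose local parameters $t_1, \dots, t_m \in \K(W)$ at $p$, so that $\widehat{\OO}_{W, p} = \K[[t_1, \dots, t_m]]$. We view all our series in this ring, where \eqref{eCleared} continues to hold by the chain rule.

Let $\mathcal{E}$ be the set of short and long edges. If $e$ is huge, then $X_e$ vanishes on $W$, so $\theta_e = 0$ and $\sigma_e = c/\pi$ by \eqref{eTheta}. If $e$ is long, then $X_e$ is non-zero at $p$. Define $n \in \K(W)^N$ by $n_1 = 0$ and
$$
n_{r + 1} - n_r =
\begin{cases}
\text{the class of $g_r$ in } \K & \text{if $r$ is short,} \\
1/X_{(r + 1, r)} & \text{if $r$ is long,} \\
0 & \text{if $r$ is huge.}
\end{cases}
$$
For short edges, $n_e$ retains its previous meaning. For long edges we have $n_e = 1/X_e$, since this identity holds on the dense set $W \cap \Sigma$. In particular the $n_e$ with $e \in \mathcal{E}$ generate $\K(W)$. With $k = n + B\theta$, the equations \eqref{eCleared} become \eqref{eODE}. The identity $\Psi = \lambda$ now says that
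$$
2 \sum_{e \in \mathcal{E}} n_e \theta_e + |B\theta|^2 \in \K,
$$
which contradicts Lemma \ref{lTrans}. This proves \eqref{eStrong} and Theorem \ref{tMain}.

\section{Uniform bounds for eigenfunctions}
\label{sSup}
It remains to prove Theorem \ref{tSup}. On $[0, 2\pi]^N$, the Bethe wave functions of Theorem \ref{tDorlas} may be normalized as
$$
\psi_n(x) = \frac{1}{\sqrt{N!}} \sum_{\omega \in S_N} \sgn(\omega) \exp\Big(\sqrt{-1} \sum_j k_{\omega(j)} x_j\Big) \prod_{j > l} \frac{k_{\omega(j)} - k_{\omega(l)} - c \sqrt{-1} \sgn(x_j - x_l)}{\sqrt{(k_{\omega(j)} - k_{\omega(l)})^2 + c^2}}.
$$
Each summand has absolute value at most $1$, so $\|\psi_n\|_\infty \leq \sqrt{N!}$. The $L^2$-norm is given by a formula conjectured by Gaudin and proved by Korepin.

\begin{prop}[{\cite{Korepin}, see also \cite{KBI}}]
\label{pNorm}
We have $\|\psi_n\|_2^2 = (2\pi)^N \det(I + \Lambda)$.
\end{prop}

Since $\Lambda$ is positive semidefinite, $\|\psi_n\|_2^2 \geq (2\pi)^N$. By Theorems \ref{tMain} and \ref{tDorlas}, every eigenfunction is an orthogonal sum $\psi = \sum_n \beta_n \psi_n$ with at most $C$ terms. The Cauchy--Schwarz inequality gives
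$$
\|\psi\|_\infty^2 \leq C N! \sum_n |\beta_n|^2 \leq \frac{C N!}{(2\pi)^N} \|\psi\|_2^2,
$$
and Theorem \ref{tSup} follows.

\end{document}
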